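\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notrem}[theorem]{Notation and Remarks}
\def\P{{\mathbb P}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\cD{{\mathcal D}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Varieties contained in many quadrics]{A structure theorem for projective varieties contained in many quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorems of Castelnuovo, Fano and Park describe the projective varieties which lie on nearly the maximal number of quadrics. We prove a structure theorem, in characteristic zero, for all nondegenerate varieties $X\subset\P^r$ which impose at most $K(r+1)$ conditions on quadrics, where $K$ is arbitrary. Such a variety has a rational fibration over a base of dimension less than $\log_2(K+1)$ whose fibres span linear spaces of dimension at most $\exp(O(\log^3K))$. Nothing is assumed about the dimension, the degree or the singularities of $X$, and the bound for the base is sharp. For toric varieties this is the dimension statement of the Freiman--Bilu theorem, with a quasi-polynomial bound. We also obtain asymptotically sharp bounds for the number of hypersurfaces of any degree containing a variety without such a fibration.
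\end{abstract}

\maketitle

\section{Introduction}

\noindent We work over an algebraically closed field $\Bbbk$ of characteristic zero. Consider a nondegenerate irreducible variety $X\subset\P^r$ of dimension $n\geq1$ and codimension $c$. Write $a_m(X)$ for the dimension of the space of forms of degree $m$ vanishing on $X$, and
\[
h_X(m)=\binom{r+m}{m}-a_m(X)
\]
for the Hilbert function. We study the geometry that is forced on $X$ when $a_m(X)$ is large.

The starting point is Castelnuovo's bound $a_2(X)\leq\binom{c+1}{2}$, whose history is surveyed in \cite{L}. Define $k\geq1$ by $a_2(X)=\binom{c+1}{2}+1-k$, so that
\begin{equation}\label{eq:k}
h_X(2)=(n+1)(r+1)-\binom{n+1}{2}+k-1.
\end{equation}
E. Park proved the following.

\begin{theorem}[Theorem 1.3 and Corollary 4.3 in \cite{P1}]\label{thm:park}
Suppose that $c\geq2$.
\begin{enumerate}
\item For all $m\geq2$ we have $h_X(m)\geq(c+1)\binom{m+n-1}{n}+\binom{m+n-1}{n-1}$, with equality exactly for varieties of minimal degree.
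\item If $k\leq c$, then $\deg X\leq c+k$.
\end{enumerate}
\end{theorem}

Problem B of \cite{P1} asks for a classification of the varieties with a given value of $k$. The cases $k=1,2$ go back to Castelnuovo and Fano (see also \cite{Z}), and the cases $k=3,4$ are treated in \cite{P1,P2}. These results rest on the theory of varieties of low degree. For $k>c$ the degree is unbounded, and that approach is no longer available. The higher Castelnuovo theory of Eisenbud and Harris \cite{H,Pk} deals with the next range, through finite sets in $\P^c$ imposing fewer than $3c$ conditions on quadrics. The function field versions of Freiman's $3k-4$ theorem \cite{BCZ,CZ,TW} concern varieties with $h_X(2)<3r$, which are curves. Here we consider all linear ranges at once.

\medskip
\begin{enumerate}
\item[] {\bf Problem.} For an arbitrary real number $K\geq2$, describe the varieties $X\subset\P^r$ with $h_X(2)\leq K(r+1)$.
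\end{enumerate}
\medskip

\noindent By \eqref{eq:k}, bounding $K$ amounts to bounding $n$ and $k/(r+1)$.

There are two basic examples. For a high Veronese embedding of an $e$-dimensional variety, the ratio $h_X(2)/(r+1)$ is close to $2^e$. For a rational normal scroll it is less than $n+1$. Thus a dimension of the first kind doubles the ratio, while a dimension along the fibres of a scroll adds only one to it. We say that $X$ is \emph{$(e,N)$-fibred} if there is a dominant rational map $X\dashrightarrow Y$ with $\dim Y\leq e$ whose general fibre lies in a linear subspace of dimension at most $N-1$. These subspaces sweep out a scroll over $Y$ containing $X$. Our main theorem says that such a scroll always exists.

\begin{theorem}\label{thm:main}
Let $K\geq2$ and $0<\varepsilon\leq1$. If $h_X(2)\leq K(r+1)$, then $X$ is $(e,N)$-fibred, where
\[
2^e<K+\varepsilon\qquad\text{and}\qquad N=\left(\varepsilon^{-1}K^{350\log_2K}\right)^{3\log_2K}.
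\]
More precisely, let $V$ be a finite-dimensional subspace of an extension field of $\Bbbk$, and let $V^2$ be the span of the products of two elements of $V$. If $\dim V^2\leq K\dim V$, then there is a subfield $L\supset\Bbbk$ with
\[
\trdeg_\Bbbk L<\log_2(K+\varepsilon)\qquad\text{and}\qquad\dim_LLV\leq N.
\]
\end{theorem}

For $\varepsilon=1$ we have $N=\exp(O(\log^3K))$. The bound for $e$ is sharp, and $\varepsilon$ cannot be omitted (Example \ref{ex:sharp}). By \eqref{eq:k}, the theorem gives a fibration with positive-dimensional fibres throughout the range
\[
k\leq(2^n-n-1-\varepsilon)(r+1)
\]
of Park's problem.

For hypersurfaces of higher degree and $1\leq e\leq n$, define integers $\gamma_{n,e}(m)$ by
\[
\sum_{m\geq1}\gamma_{n,e}(m)z^m=\frac{1}{(1-z)^{n-e}}\sum_{i\geq1}i^ez^i.
\]
In particular
\[
\gamma_{n,1}(m)=\binom{m+n-1}{n},\qquad\gamma_{n,n}(m)=m^n,\qquad\gamma_{n,e}(2)=2^e+n-e.
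\]
The leading term in Theorem \ref{thm:park}.(1) is the case $e=1$ of the next result.

\begin{theorem}\label{thm:higher}
Let $1\leq e\leq n$, $m\geq2$ and $\varepsilon>0$. There is a number $N=N(n,m,\varepsilon)$ such that every $n$-dimensional $X\subset\P^r$ which is not $(e-1,N)$-fibred satisfies
\[
a_m(X)\leq\binom{r+m}{m}-\bigl(\gamma_{n,e}(m)-\varepsilon\bigr)(r+1).
\]
The constant $\gamma_{n,e}(m)$ is best possible for all $n$, $e$ and $m$.
\end{theorem}

Theorem \ref{thm:main} has the following two consequences, in which $K$, $\varepsilon$ and $N$ are as in that theorem.

\begin{corollary}\label{cor:degree}
Suppose that $h_X(2)\leq K(r+1)$ and that $X$ is a component of the intersection of the quadrics containing it. Then a general point of $X$ lies on a subvariety of $X$ of dimension greater than $n-\log_2(K+\varepsilon)$ and degree at most $2^N$.
\end{corollary}

\begin{corollary}\label{cor:toric}
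A finite set $A\subset\Z^d$ with $|A+A|\leq K|A|$ is covered by at most $N$ translates of a linear subspace of dimension less than $\log_2(K+\varepsilon)$.
\end{corollary}

With an unspecified $N$, Corollary \ref{cor:toric} is a theorem of Freiman and Bilu \cite{F,B}. Green and Tao \cite{GT} gave a quantitative proof by compressions. If one does not insist on the sharp dimension, quasi-polynomial bounds are due to Sanders \cite{S} and polynomial bounds to Gowers, Green, Manners and Tao \cite{GGMT}. We use none of these theorems, and they do not yield Theorem \ref{thm:main} simply by passing to leading monomials. For instance, the span of $1,x,\dots,x^d,y,\dots,y^d$ has dimension greater than $d$ over every subfield of $\Bbbk(x,y)$ of transcendence degree one, although in general linear coordinates its leading exponents lie on two parallel lines.

The proof uses the differential operators which annihilate $V$. Let $S_t(V)$ be the common zero set of the symbols of those of order at most $t$. Leibniz's rule gives
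\[
S_t(V)+S_t(V)\subset S_t(V^2).
\]
The dimension of $S_t(V)$ soon falls to about $\log_2K$, so it is constant on a long interval of values of $t$. A count of jets shows that $S_t(V^2)$ has the same dimension there, and so $S_t(V)$ is a linear space. It defines a distribution on $X$. We then lower the weight of the derivations in this distribution and repeat the argument. This shows that the distribution is integrable and that its leaves span linear spaces of bounded dimension.

Section 2 relates $S_t$ to the growth of jets. Section 3 collects the consequences of the inequality $\dim V^2\leq K\dim V$. The fibration is constructed in Section 4. Theorem \ref{thm:main} and its corollaries are proved in Section 5, and Theorem \ref{thm:higher} in Section 6.

\begin{remark}
(1) Differentiating sections at a general point to produce a fibration is familiar from the theory of Seshadri constants \cite{EKL,N,HK,AI}. That theory is asymptotic and depends on the volume of a line bundle, which $h_X(2)$ does not control. The sets of leading exponents used below are those of \cite{KK,LM}. The use of compressions and cubes in Section 3 is taken from \cite{GT}. Proposition \ref{prop:integrable} plays the role of Gabber's involutivity theorem \cite{G}, which says nothing here because our $D$-modules have finite rank.

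(2) We do not know whether Theorem \ref{thm:main} holds in positive characteristic, or whether $N$ can be made polynomial in $K$ if one allows $e=O(\log K)$. The numerical constants have not been optimized.
\end{remark}

\section{Differential operators annihilating a linear system}

\noindent Let $F=\Bbbk(X)$, and let $V\subset F$ be spanned by the ratios $X_i/X_0$ of the homogeneous coordinates. Then $1\in V$ and $\dim V^m=h_X(m)$. The letters $U$ and $U'$ denote nonzero finite-dimensional $\Bbbk$-subspaces of $F$, and $UU'$ is the span of the products. We write $\N=\{0,1,2,\dots\}$.

Let $\Theta=\Der_\Bbbk(F)$, an $F$-vector space of dimension $n$. Let $D$ be the ring of operators on $F$ generated by $F$ and $\Theta$, and let $\Ann(U)\subset D$ be the left ideal of operators vanishing on $U$. We need the classical lemma on Wronskians.

\begin{lemma}\label{lem:wronski}
Let $\cD\subset\Theta$ be an $F$-subspace, $L\subset F$ the field annihilated by $\cD$, and $D'$ the ring generated by $F$ and $\cD$. Then
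\[
\dim_FD'/(D'\cap\Ann(U))=\dim_LLU.
\]
In particular $\dim_FD/\Ann(U)=\dim U$.
\end{lemma}

\begin{proof}
Choose $u_1,\dots,u_l\in U$ forming an $L$-basis of $LU$. The operators in $D'$ are $L$-linear, so we must show that $P\mapsto(Pu_1,\dots,Pu_l)$ maps $D'$ onto $F^l$. Otherwise there is a nontrivial relation $\sum c_iPu_i=0$ valid for all $P\in D'$. Take one with as few terms as possible and with some $c_i=1$. Apply $\theta\in\cD$ and subtract the relation for $\theta P$. The result is the shorter relation $\sum\theta(c_i)Pu_i=0$. Hence all $c_i$ lie in $L$, and $P=1$ gives a contradiction.
\end{proof}

\begin{notrem}\label{nr}
Fix an $F$-basis $\theta_1,\dots,\theta_n$ of $\Theta$. Its members need not commute. The ordered monomials $\theta^\alpha=\theta_1^{\alpha_1}\cdots\theta_n^{\alpha_n}$ form a basis of $D$ as a left $F$-vector space.
\smallskip

\noindent (A) A \emph{weight} is a vector $w\in\Q^n$ with $0<w_i\leq1$. The \emph{$w$-order} of $P=\sum c_\alpha\theta^\alpha$ is the largest value of $w\cdot\alpha$ with $c_\alpha\neq0$. The \emph{$w$-symbol} of $P$ is the sum of the corresponding terms $c_\alpha\xi^\alpha$ in $F[\xi]=F[\xi_1,\dots,\xi_n]$. If each bracket $[\theta_i,\theta_j]$ has $w$-order at most $w_i+w_j$, then reordering a product does not increase weights, and the $w$-order is a ring filtration. We call $w$ \emph{admissible} if all these inequalities are strict. The associated graded ring is then the commutative ring $F[\xi]$.

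Let $w$ be admissible. The $w$-symbols of the elements of $\Ann(U)$ span a weighted homogeneous ideal $I^w(U)\subset F[\xi]$ of colength $\dim U$. Put
\[
\omega^w_U(s)=\dim_F\bigl(F[\xi]/I^w(U)\bigr)_{\leq s}.
\]
This is the dimension of the image in $D/\Ann(U)$ of the operators of $w$-order at most $s$. The \emph{standard weight} $(1,\dots,1)$ is admissible, and for it we omit the superscript $w$. Clearly $\omega_U(s)\leq\omega_U^w(s)$.
\smallskip

\noindent (B) By Leibniz's rule, $f\mapsto\hat f=\sum\theta^\alpha(f)z^\alpha/\alpha!$ is a ring homomorphism $F\to F[[z_1,\dots,z_n]]$. Let $\hat U$ be the $F$-span of the image of $U$. Give $z_i$ the weight $w_i$, and let $G^w(U)\subset F[z]$ be the span of the parts of lowest weight of the elements of $\hat U$. Then
\begin{equation}\label{eq:G}
G^w(U)\,G^w(U')\subset G^w(UU').
\end{equation}
Pair both $\theta^\alpha$ and $\xi^\alpha$ with $z^\beta$ to give $\alpha!$ if $\alpha=\beta$ and $0$ otherwise. Then $\langle P,\hat f\rangle=Pf$, so $\Ann(U)=\hat U^\perp$. It follows that $I^w(U)$ and $G^w(U)$ are orthogonal, and by counting dimensions each is the orthogonal space of the other. Since $I^w(U)$ is an ideal, $G^w(U)$ is stable under all $\partial/\partial z_i$.
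\smallskip

\noindent (C) Let $\bar F$ be an algebraic closure of $F$. For an integer $t\geq1$, let
\[
S^w_t(U)\subset\bar F^n
\]
be the common zero set of the homogeneous elements of $I^w(U)$ of weight at most $t$. It decreases as $t$ grows and increases with $U$. It is stable under weighted scaling, so each of its components contains the origin. For the standard weight it is a cone in $\Theta^*\otimes\bar F$ which does not depend on the basis.

A point $\eta$ lies in $S_t^w(U)$ exactly when the components of $\exp(\eta\cdot z)$ of weight at most $t$ lie in $G^w(U)\otimes\bar F$. So \eqref{eq:G} gives
\begin{equation}\label{eq:S}
S^w_t(U)+S^w_t(U')\subset S^w_t(UU').
\end{equation}

\noindent (D) Choose a monomial order refining the weight. Let $B(U)\subset\N^n$ be the set of exponents of the monomials outside the initial ideal of $I^w(U)$. It is a \emph{down-set}: with $\alpha$ it contains every $\beta\in\N^n$ such that $\beta\leq\alpha$ coordinatewise. It has $\dim U$ elements, and $\omega^w_U(s)$ of them have weight at most $s$. By (B), it is also the set of smallest exponents of the nonzero elements of $G^w(U)$. Hence
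\begin{equation}\label{eq:B}
B(U)+B(U')\subset B(UU').
\end{equation}

Suppose that $\dim S^w_t(U)\geq j$. Then $S_t^w(U)$ projects dominantly to some $j$ of the coordinates. No nonzero homogeneous element of $I^w(U)$ of weight at most $t$ involves only these coordinates. Order the monomials first by weight, then by their degree in the other $n-j$ variables, and then lexicographically. For this order,
\begin{equation}\label{eq:simplex}
B(U)\supset\Delta_t:=\{\alpha\in\N^j\mid w\cdot\alpha\leq t\},
\end{equation}
where $\N^j\subset\N^n$ corresponds to the chosen coordinates.
\end{notrem}

The next two propositions say that $\dim S_t^w$ is an exponent of growth for $\omega^w$. In both of them $w$ is admissible.

\begin{proposition}\label{prop:up}
If $\dim S^w_t(U')\geq j$, then for all $s>0$,
\[
\omega^w_{UU'}(s+t)\geq\Bigl(\frac{t}{s+j}\Bigr)^j\omega^w_U(s).
\]
\end{proposition}

\begin{proof}
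Choose the order so that $B(U')\supset\Delta_t$. The elements of $B(U)$ of weight at most $s$ meet at least $\omega^w_U(s)/|\Delta_s|$ cosets of $\Z^j$. By \eqref{eq:B}, each of these cosets contains at least $|\Delta_t|$ elements of $B(UU')$ of weight at most $s+t$. The unit cubes based at the points of $\Delta_t$ cover the real simplex $\{x\geq0,\ w\cdot x\leq t\}$, and those based at the points of $\Delta_s$ lie in $\{x\geq0,\ w\cdot x\leq s+j\}$. Comparing volumes gives $|\Delta_t|/|\Delta_s|\geq(t/(s+j))^j$.
\end{proof}

\begin{proposition}\label{prop:down}
Let $t\geq1$ be an integer.
\begin{enumerate}
\item If homogeneous elements of $F[\xi]$ of weight at most $t$ have no common zero in $\bar F^n\setminus\{0\}$, then the ideal they generate contains every monomial of weight at least $nt$.
\item If $\dim S_t^w(U)\leq j$, then for all integers $a\geq nt$ and $s\geq2a$,
\[
\omega^w_U(s)\leq(s/a)^j\,\omega^w_U(2a).
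\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $w_i=p_i/q$ with positive integers $p_i\leq q$, and substitute $\xi_i=x_i^{p_i}$. The standard graded ring $F[x]$ is free over $F[\xi]$, with a basis of $p=p_1\cdots p_n$ monomials of degree less than $nq$.

(1) The extended ideal contains a regular sequence of $n$ forms of degree $tq$. So it contains all forms of degree at least $ntq$. Now contract to $F[\xi]$.

(2) Let $A=F[x]/I^w(U)F[x]$ and $H(d)=\dim A_{\leq d}$. Then
\[
p\,\omega_U^w(s)\leq H((s+n)q)\qquad\text{and}\qquad H(2aq)\leq p\,\omega^w_U(2a).
\]
Adjoin $j$ general linear forms $l_1,\dots,l_j$ to the equations of $A$ of degree at most $tq$. As in (1), the quotient vanishes in degrees at least $ntq$. So $A$ is generated over $F[l_1,\dots,l_j]$ in degrees at most $aq$. Therefore $d\mapsto H(aq+d)$ is the Hilbert function of a module generated in degree zero over a polynomial ring in $j+1$ variables, namely a shifted truncation of $A[x_0]$.

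For such a module, the Hilbert function divided by $\binom{d+j}{j}$ is nonincreasing. Indeed, by passing to an initial module we may assume that it is the quotient of the ring by a monomial ideal. If we delete a random factor from a uniformly random monomial of degree $d+1$, we get a uniformly random monomial of degree $d$. If the former is outside the ideal, then so is the latter. This proves the monotonicity.

Since $\binom{x+j}{j}\leq(x/y)^j\binom{y+j}{j}$ for $x\geq y>0$, we conclude that
\[
H((s+n)q)\leq\Bigl(\frac{s+n-a}{a}\Bigr)^jH(2aq)\leq(s/a)^jH(2aq).\qedhere
\]
\end{proof}

The sharp constants in our theorems come from the following estimate.

\begin{proposition}\label{prop:thick}
If $\dim S_t(U)\geq j\geq1$, then for all $m\geq1$,
\[
\dim U^m\geq m^j\Bigl(\dim U-\frac jt\dim U^2\Bigr).
\]
\end{proposition}

\begin{proof}
Choose the order so that $B=B(U)$ contains $\Delta_t$, and let $u=(1,\dots,1)\in\N^j$. Then $B$ contains $0,u,\dots,\lfloor t/j\rfloor u$. Let $\nu$ be the number of lines parallel to $u$ which meet $B$. Each contains more than $t/j$ points of $B+B$, so $\nu\leq(j/t)\dim U^2$.

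Since $B$ is a down-set, it meets each of these lines in consecutive lattice points. So there are $|B|-\nu$ points $b\in B$ with $b+u\in B$, and for these $b+\{0,1\}^j\subset B$. By \eqref{eq:B}, $B(U^m)$ contains the corresponding boxes $mb+\{0,\dots,m-1\}^j$, which are pairwise disjoint.
\end{proof}

\section{Linear systems with a small square}

\noindent In this section and the next we assume that
\[
\dim V^2\leq K\dim V,\qquad K\geq2,
\]
and we put $\ell=\log_2K$. The first part of the following lemma is Lecouvey's form of Pl\"unnecke's inequality \cite{Le}. We recall its proof, which follows Petridis \cite{Pe}.

\begin{lemma}\label{lem:plunnecke}
We have $\dim V^j\leq K^j\dim V$ for all $j\geq1$, and $n\leq2K-2$.
\end{lemma}

\begin{proof}
Choose a nonzero subspace $U\subset V$ minimizing $\kappa=\dim UV/\dim U$. Then $\kappa\leq K$. Let $C\subset F$ be a subspace with basis $f_1,\dots,f_l$, and put $U_i=\{u\in U\mid f_iu\in f_1U+\dots+f_{i-1}U\}$. Then
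\[
\dim CUV\leq\sum_i(\dim UV-\dim U_iV)\leq\kappa\sum_i(\dim U-\dim U_i)=\kappa\dim CU.
\]
Taking $C=V^{j-1}$ and using induction, we get $\dim V^j\leq\dim UV^j\leq K^j\dim V$.

Since $k\geq1$ and $n\leq r$, \eqref{eq:k} gives $h_X(2)\geq(n+2)(r+1)/2$. Hence $n\leq2K-2$.
\end{proof}

The same kind of inequality holds for jets of every order.

\begin{proposition}\label{prop:compare}
For every admissible weight $w$, every $j\geq1$ and every $s\geq0$,
\[
\omega^w_{V^j}(s)\leq K^{j+1}\omega^w_V(s).
\]
\end{proposition}

\begin{proof}
Let $\Delta=\{\alpha\in\N^n\mid w\cdot\alpha\leq s\}$, $B=B(V)$ and $C=B(V^j)\cap\Delta$. We claim that
\begin{equation}\label{eq:compress}
|(x-B)\cap\Delta|\leq|B\cap\Delta|\qquad\text{for all }x\in\Z^n.
\end{equation}
To \emph{compress} a finite subset of $\Z^n$ in direction $i$ is to replace its intersection with each line in that direction by the initial segment of $\N$ of the same size. This preserves cardinalities and inclusions, and it fixes down-sets. Compress successively in the directions $1,\dots,n$. The $i$th step replaces the coordinate $x_i-b_i$ of the points of $x-B$ by $b_i$, so $x-B$ becomes $B$. Hence $(x-B)\cap\Delta$ becomes a subset of $B\cap\Delta$, which proves \eqref{eq:compress}.

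By \eqref{eq:compress}, each element of $B+C$ has at most $\omega_V^w(s)$ representations as a sum. Also $|B+C|\leq\dim V^{j+1}\leq K^{j+1}|B|$. Therefore $|B||C|\leq K^{j+1}|B|\,\omega_V^w(s)$.
\end{proof}

\begin{proposition}\label{prop:log}
\begin{enumerate}
\item $\omega_V(s)\leq(ns+1)^{3\ell}$ for all integers $s\geq0$.
\item If $t\geq4K^2$ and $e=\dim S_t(V)$, then $2^e\leq2K$ and $2^e\leq K+4K^3/t$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If an element of $B=B(V)$ has $j$ nonzero coordinates, then $B$ contains a cube $\{0,1\}^j$. The sets $2b+\{0,1\}^j$ with $b\in B$ are disjoint and lie in $B(V^3)$. So $2^j\leq K^3$, that is, $j\leq3\ell$. There are at most $(ns+1)^{3\ell}$ vectors in $\{0,\dots,s\}^n$ with at most $3\ell$ nonzero coordinates.

(2) We may assume that $e\geq1$. Proposition \ref{prop:thick} with $m=2$ gives $K\geq2^e(1-eK/t)$, and $eK/t\leq2K^2/t\leq1/2$. Both inequalities follow.
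\end{proof}

\section{Construction of the fibration}

\noindent Put $R=\lceil K^{20}\rceil$. For an integer $t_0\geq4K^2$ we write $t_i=R^it_0$. We abbreviate $\omega_V$ and $\omega^w_V$ to $\omega$ and $\omega^w$. The whole section is the proof of the following result.

\begin{theorem}\label{thm:plateau}
Suppose that $\dim S_{t_0}(V)=\dim S_{t_6}(V)=e$. Then there is a subfield $L$ of $F$, containing $\Bbbk$, with $\trdeg_\Bbbk L\leq e$ and $\dim_LLV\leq\omega(t_4)$.
\end{theorem}

We keep these hypotheses until the end of the section. Note that $2^e\leq2K$ and $6n\leq R$. Proposition \ref{prop:down} at $t_0$ gives
\begin{equation}\label{eq:upper}
\omega(s)\leq(s/a)^e\,\omega(2a)\qquad\text{for integers }a\geq t_1,\ s\geq2a.
\end{equation}
Proposition \ref{prop:up} at $t_6$, together with Proposition \ref{prop:compare}, gives
\begin{equation}\label{eq:lower}
K^3\omega(2t_6)\geq\Bigl(\frac{t_6}{2s}\Bigr)^e\omega(s)\qquad\text{for }n\leq s\leq t_6.
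\end{equation}

\begin{proposition}\label{prop:linear}
Let $w$ be admissible, and let $\sigma\geq t_1$ be an integer such that
\begin{equation}\label{eq:comparable}
\omega^w(s)\leq\omega(3s)\qquad\text{for all integers }s\geq\sigma.
\end{equation}
If $R\sigma\leq T\leq t_5$, then $S^w_T(V)=S^w_T(V^2)$, and this set is a linear subspace of dimension $e$.
\end{proposition}

\begin{proof}
First we show that $\dim S^w_T(V^3)\leq e$. Suppose not. We apply in turn Proposition \ref{prop:up} with $s=2\sigma$, Proposition \ref{prop:compare}, \eqref{eq:comparable} and \eqref{eq:upper}. This gives
\[
\Bigl(\frac{T}{3\sigma}\Bigr)^{e+1}\omega(2\sigma)\leq\omega^w_{V^4}(2T)\leq K^5\omega(6T)\leq K^5\Bigl(\frac{6T}{\sigma}\Bigr)^e\omega(2\sigma).
\]
Thus $R\leq T/\sigma\leq3\cdot18^eK^5\leq96K^{10}$, which is false.

Next we show that $\dim S^w_T(V)\geq e$. Suppose not, and put $a=nT$, so that $6a\leq t_6$. By \eqref{eq:lower}, Proposition \ref{prop:down} and \eqref{eq:comparable},
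\[
K^{-3}\Bigl(\frac{t_6}{12a}\Bigr)^e\omega(6a)\leq\omega^w(2t_6)\leq\Bigl(\frac{2t_6}{a}\Bigr)^{e-1}\omega(6a).
\]
Thus $R\leq t_6/T\leq24^enK^3\leq64K^9$, which is again false.

Let $Z$ be a component of $S_T^w(V)$ of dimension at least $e$, and let $Z'$ be any component of $S^w_T(V^2)$. Both contain the origin. So the closure of $Z+Z'$ is irreducible and contains $Z$ and $Z'$. By \eqref{eq:S} its dimension is at most $e$, and hence it equals $Z$. Since $V\subset V^2$, it follows that
\[
Z=S^w_T(V)=S^w_T(V^2),\qquad\dim Z=e,\qquad Z+Z=Z.
\]
With each point, $Z$ contains its positive integer multiples, and so the line which it spans. Therefore $Z$ is a linear subspace.
\end{proof}

For the standard weight we may take $\sigma=t_1$. So $\Lambda=S_T(V)$ is the same linear subspace for all $t_2\leq T\leq t_5$. It is stable under the Galois group of $\bar F/F$, and hence defined over $F$. Let $\cD\subset\Theta$ consist of the derivations whose symbols vanish on $\Lambda$. From now on we use a basis of $\Theta$ in which $\theta_{e+1},\dots,\theta_n$ span $\cD$. We mark the first $e$ coordinates with one prime and the others with two. Thus $\xi=(\xi',\xi'')$, $z=(z',z'')$ and
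\[
\Lambda=\{\xi''=0\}.
\]
For $J\subset\{e+1,\dots,n\}$ and a rational number $0<\lambda\leq1$, let $w(J,\lambda)$ be the weight which equals $\lambda$ on $J$ and $1$ elsewhere. Changing the weight in this way does not move $\Lambda$.

\begin{proposition}\label{prop:walk}
Let $w=w(J,\lambda_0)$, $\sigma$ and $T$ satisfy the hypotheses of Proposition \ref{prop:linear}. Then $S_T^w(V)=S^w_T(V^2)=\Lambda$. In particular, $G^w(V)$ contains all monomials in $z'$ of degree at most $T$.
\end{proposition}

\begin{proof}
Let $\lambda\in[\lambda_0,1]$ be rational. The weight $w(J,\lambda)$ is admissible, because admissibility is a convex condition. It satisfies \eqref{eq:comparable}, because raising weights does not increase $\omega^w$. So $S(\lambda):=S_T^{w(J,\lambda)}(V)$ is a linear subspace of dimension $e$, and $S(1)=\Lambda$.

Bigrade $F[\xi]$ by the degree in the variables indexed by $J$ and the degree in the others. For $\lambda<1$, the linear space $S(\lambda)$ is stable under a scaling with different exponents on the two groups of variables. So its ideal is bihomogeneous. The same is true of $S(1)$.

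Only finitely many monomials have $w(J,\lambda_0)$-weight at most $T$. Subdivide $[\lambda_0,1]$ at the finitely many rational values where the weight of one of them crosses $T$, or where two of them with different bidegrees have the same weight. Let $\lambda'$ be a rational interior point of one of the pieces, and let $\lambda$ be an endpoint of that piece. Suppose that $P\in\Ann(V)$ has $w(J,\lambda')$-order at most $T$. Then its $w(J,\lambda)$-order is at most $T$, and its $w(J,\lambda')$-symbol is a bihomogeneous component of its $w(J,\lambda)$-symbol. The latter vanishes on $S(\lambda)$, and hence so does the former. Thus $S(\lambda)\subset S(\lambda')$, and these spaces are equal since they have the same dimension. Passing from piece to piece, we get $S(\lambda_0)=\Lambda$.

It follows that no monomial in $\xi'$ alone occurs in a homogeneous element of $I^w(V)$ of weight at most $T$. This is the last assertion.
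\end{proof}

Put $\rho=3nt_2$, so that $2\rho\leq t_3$.

\begin{corollary}\label{cor:nilpotent}
If $\lambda\geq1/3$ and $w=w(J,\lambda)$ is admissible, then $S^w_T(V)=\Lambda$ for $t_2\leq T\leq t_5$, and $I^w(V)$ contains every monomial in $\xi''$ of degree $\rho$.
\end{corollary}

\begin{proof}
An operator of $w$-order at most $s$ has order at most $3s$. So Proposition \ref{prop:walk} applies with $\sigma=t_1$. This gives the first assertion, and shows that $S^w_{t_2}(V^2)$ meets $\{\xi'=0\}$ only at the origin. By Proposition \ref{prop:down}.(1), the ideal $(\xi')+I^w(V^2)$ contains all monomials of weight at least $nt_2$. Dually, no nonzero homogeneous element of $G^w(V^2)$ of weight at least $nt_2$ is independent of $z'$.

Let $g\in G^w(V)$ be homogeneous of weight between $nt_2$ and $\rho$. Taylor's formula reads
\[
g(0,z'')=\sum_{|\beta|\leq\rho}\frac{(-z')^\beta}{\beta!}\,\partial_{z'}^\beta g.
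\]
In each term both factors belong to $G^w(V)$. So $g(0,z'')\in G^w(V^2)$, and therefore $g(0,z'')=0$. A monomial in $\xi''$ of degree $\rho$ has weight between $nt_2$ and $\rho$. It is thus orthogonal to $G^w(V)$ and lies in $I^w(V)$.
\end{proof}

\begin{proposition}\label{prop:integrable}
The space $\cD$ is closed under the Lie bracket.
\end{proposition}

\begin{proof}
Fix distinct $i,j>e$ and write $[\theta_i,\theta_j]=\sum c_l\theta_l$. The weight $w(\{i\},1/3)$ is admissible. By Corollary \ref{cor:nilpotent}, $\Ann(V)$ contains an operator $\theta_i^\rho+\sum b_\alpha\theta^\alpha$ in which every $\alpha$ satisfies
\[
\frac{\alpha_i}{3}+(|\alpha|-\alpha_i)<\frac\rho3.
\]
Let $v=w(\{i,j\},1/2)$. For each such $\alpha$ we have $v\cdot\alpha<\rho/2$, as one sees on multiplying the inequality by $3/2$. The same holds with $i$ and $j$ exchanged.

The weight $v$ need not be admissible, but it defines a ring filtration on $D$. In the associated graded ring, $F$ and the classes $\xi_l$ with $l\neq i,j$ are central. The classes $x$ of $\theta_i$ and $y$ of $\theta_j$ satisfy
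\[
xy-yx=\zeta:=\sum_{l\neq i,j}c_l\xi_l.
\]
We have just seen that the graded left ideal $\mathfrak a$ associated to $\Ann(V)$ contains $x^\rho$ and $y^\rho$.

We claim that $\zeta^{2\rho-1-a}x^a\in\mathfrak a$ for $0\leq a\leq2\rho-1$. This is clear for $a\geq\rho$. For $a<\rho$ we use descending induction. Multiply the identity
\[
x^{\rho+a}y^\rho=\sum_{b=0}^\rho b!\binom{\rho+a}{b}\binom{\rho}{b}\zeta^by^{\rho-b}x^{\rho+a-b}
\]
by $\zeta^{\rho-1-a}$. The left side lies in $\mathfrak a$, and by induction so do the terms with $b<\rho$. The remaining term is a nonzero integer multiple of $\zeta^{2\rho-1-a}x^a$. This proves the claim.

Taking $a=0$, we find $P\in\Ann(V)$ with $v$-symbol $\zeta^{2\rho-1}$, unless $\zeta=0$. For rational $\lambda$ slightly larger than $1/2$, the weight $w=w(\{i,j\},\lambda)$ is admissible, and the $w$-symbol of $P$ is still $\zeta^{2\rho-1}$. Its weight is less than $t_3$. So in either case $\zeta$ vanishes on $S^w_{t_3}(V)=\Lambda$. This means that $c_1=\dots=c_e=0$.
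\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plateau}]
Let $J=\{e+1,\dots,n\}$. By Proposition \ref{prop:integrable}, the weight $w(J,\lambda)$ is admissible for every rational $\lambda\in(0,1]$. Put $\tau=R\rho\leq t_4$ and
\[
C(\lambda)=\{\beta\in\N^n : |\beta'|<\lambda(\tau-|\beta''|)\}.
\]
Call $\lambda$ \emph{good} if $I^{w(J,\lambda)}(V)$ contains every monomial in $\xi''$ of degree $\tau$. Equivalently, every ordered monomial in $\theta''$ of degree $\tau$ is congruent modulo $\Ann(V)$ to an $F$-linear combination of the $\theta^\beta$ with $\beta\in C(\lambda)$. By Corollary \ref{cor:nilpotent}, $1$ is good.

It is enough to show that $1/\tau$ is good. Indeed, every $\beta\in C(1/\tau)$ has $\beta'=0$ and $|\beta''|<\tau$. As $\cD$ is closed under the bracket, the ring generated by $F$ and $\cD$ is then spanned modulo $\Ann(V)$ by the monomials in $\theta''$ of degree less than $\tau$. Let $L$ be the field annihilated by $\cD$. Lemma \ref{lem:wronski} gives $\dim_LLV\leq\omega(\tau)$, and $\cD\subset\Der_L(F)$ gives $\trdeg_\Bbbk L\leq e$.

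Suppose then that $1/\tau$ is not good. The set $C(\lambda)$ increases with $\lambda$. There is a partition of $(0,1]$ into finitely many intervals $(a,b]$ with rational endpoints, on each of which it is constant. So there is a largest $\lambda$ which is not good, and it is rational and less than $1$. Put $w=w(J,\lambda)$. We derive a contradiction in three steps.
\smallskip

\emph{Step 1.} Values slightly larger than $\lambda$ are good. So each monomial in $\theta''$ of degree $\tau$ is congruent to a combination of the $\theta^\beta$ with $w\cdot\beta\leq\lambda\tau$ and $|\beta''|<\tau$. Taking symbols, we see that $F[\xi]/I^w(V)$ is spanned by the monomials $\xi^\beta$ with $|\beta''|<\tau$. By induction on the weight, the operators of $w$-order at most $s$ are spanned modulo $\Ann(V)$ by the $\theta^\beta$ with $w\cdot\beta\leq s$ and $|\beta''|<\tau$. Therefore
\begin{equation}\label{eq:shift}
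\omega^w(s)\leq\omega(s+\tau)\qquad\text{for all }s\geq0.
\end{equation}
Proposition \ref{prop:walk} now applies with $\sigma=\tau$ and $T=R\tau$. Hence $G^w(V)$ contains all monomials in $z'$ of degree at most $\tau$.
\smallskip

\emph{Step 2.} Using the standard weight, define the graded space
\[
\Sigma=\{g(0,z'')\mid g\in G(V)\},\qquad\mu=\dim\Sigma\geq1.
\]
Its orthogonal space in $F[\xi'']$ is $I(V)\cap F[\xi'']$. So the elements of $\Sigma$ have degree less than $\rho$, and $F[\xi]/I(V)$ is generated over $F[\xi']$ by $\mu$ homogeneous elements. In particular
\begin{equation}\label{eq:mu}
\omega(s)\leq\mu\binom{s+e}{e}.
\end{equation}

Moreover $\Sigma\subset G^w(V)$. To see this, let $g\in G(V)$ be homogeneous of degree $d$ with $g(0,z'')\neq0$. It is the part of lowest degree of some $f\in\hat V$. Every monomial of $f$ has $w$-weight at least $\lambda d$. Since $\lambda<1$, equality holds only for the monomials in $z''$ of degree $d$. So $g(0,z'')$ is the part of $f$ of lowest $w$-weight.
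\smallskip

\emph{Step 3.} Since $\lambda$ is not good, there is a homogeneous $g\in G^w(V)$ such that $g(0,z'')$ is a nonzero form of degree $\tau$. By differentiating with respect to $z''$, we obtain homogeneous elements $g_0,\dots,g_{R-1}\in G^w(V)$ such that $g_i(0,z'')$ is a nonzero form of degree $i\rho$. Consider the products
\[
p\,g_i\,(z')^\beta\qquad(0\leq i<R,\quad|\beta|\leq\tau),
\]
where $p$ runs through a homogeneous basis of $\Sigma$. They belong to $G^w(V^3)$ and have weight at most $2\tau$. Their parts of lowest degree in $z'$ are $p\,g_i(0,z'')(z')^\beta$. These are linearly independent, because $p\,g_i(0,z'')$ has degree in $[i\rho,(i+1)\rho)$. Hence the products are linearly independent too.

Proposition \ref{prop:compare}, \eqref{eq:shift} and \eqref{eq:mu} now give
\[
R\mu\binom{\tau+e}{e}\leq\omega^w_{V^3}(2\tau)\leq K^4\omega(3\tau)\leq3^eK^4\mu\binom{\tau+e}{e}.
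\]
So $R\leq3^eK^4\leq4K^6$, which is the required contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\noindent It remains to find an interval on which $\dim S_t(V)$ is constant.

\begin{theorem}\label{thm:field}
Suppose that $\dim V^2\leq K\dim V$ with $K\geq2$. Let $\ell=\log_2K$, and let $t\geq4K^2$ be an integer. Then there is a subfield $L$ of $F$, containing $\Bbbk$, with
\[
\trdeg_\Bbbk L\leq\dim S_t(V)\qquad\text{and}\qquad\dim_LLV\leq N_0:=\bigl(tK^{338\ell}\bigr)^{3\ell}.
\]
In particular $X$ is $(\dim S_t(V),N_0)$-fibred.
\end{theorem}

\begin{proof}
The dimensions of $S_{tR^{6i}}(V)$ for $i\geq0$ form a nonincreasing sequence of nonnegative integers. By Proposition \ref{prop:log}.(2), they are at most $\ell+1$. So for some $i\leq\ell+1$ the terms with indices $i$ and $i+1$ are equal. We apply Theorem \ref{thm:plateau} with $t_0=tR^{6i}$. Since $R\leq K^{21}$ and $\ell\geq1$, we have
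\[
nt_4+1\leq2KtR^{6\ell+10}\leq tK^{338\ell}.
\]
Proposition \ref{prop:log}.(1) gives $\omega(t_4)\leq N_0$.

The inclusion $L\subset F$ defines a dominant rational map $X\dashrightarrow Y$ with $\Bbbk(Y)=L$. The functions $X_i/X_0$ satisfy $r+1-\dim_LLV$ independent linear relations over $L$. At a general point of $Y$, these specialize to independent linear equations of the fibre.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:field} with
\[
t=\lfloor4K^3/\varepsilon\rfloor+1\leq K^6/\varepsilon.
\]
Then $N_0\leq N$, and $e=\dim S_t(V)$ satisfies $2^e<K+\varepsilon$ by Proposition \ref{prop:log}.(2).

Now let $V$ be a subspace of an arbitrary extension field. We may assume that $\dim V\geq2$. After dividing by a nonzero element we have $1\in V$, and we replace the field by $\Bbbk(V)$. Then $V$ comes from a nondegenerate projective variety as in Section 2, and the same argument applies.
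\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:degree}]
Let $W$ be the intersection of the quadrics containing $X$. Let $x\in X$ be general, and let $\Pi$ be the span of the fibre through $x$. Some component of $W\cap\Pi$ through $x$ has dimension at least $n-e$. It lies in $X$, because $x$ lies on no other component of $W$. By B\'ezout's theorem its degree is at most $2^{\dim\Pi}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:toric}]
We may assume that $0\in A$ and that $A$ generates $\Z^n$ with $n\geq1$. Let $V$ be spanned by the monomials $x^a$ with $a\in A$, so that $\dim V^2=|A+A|$. Use the basis $\theta_i=x_i\partial/\partial x_i$. An operator $\sum c_\alpha\theta^\alpha$ annihilates $V$ exactly when the polynomial $\sum c_\alpha\xi^\alpha$ vanishes on $A$. So $I(V)$ is defined over $\Q$, and so is the space $\Lambda$ in the proof of Theorem \ref{thm:plateau}. The ring generated by $F$ and $\cD$ corresponds to the polynomials which are invariant under translation by $\Lambda$. By Lemma \ref{lem:wronski}, $\dim_LLV$ is therefore the number of cosets of $\Lambda$ which meet $A$. The bounds in the proof of Theorem \ref{thm:main} apply to this number and to $\dim\Lambda$.
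\end{proof}

\section{Hypersurfaces of higher degree}

\noindent We combine Theorem \ref{thm:field} and Proposition \ref{prop:thick} with the hyperplane section inequality, which is also the inductive step in \cite{P1}.

\begin{proof}[Proof of Theorem \ref{thm:higher}]
Put $K=\gamma_{n,e}(m)\geq2$ and $\eta=\varepsilon/K$. Choose an integer $t\geq\max\{4K^2,2nK/\eta\}$, and take $N\geq\max\{N_0,2n/\eta\}$ with $N_0$ as in Theorem \ref{thm:field}. Suppose that $X$ is not $(e-1,N)$-fibred. In particular $r+1>N$. We have to show that $h_X(m)\geq(1-\eta)K(r+1)$. Since $h_X$ is nondecreasing, we may assume that $h_X(2)\leq K(r+1)$. Theorem \ref{thm:field} then gives $\dim S_t(V)\geq e$.

So there are $e$ of the variables $\xi_i$ in which $I(V)$ contains no nonzero form of degree at most $t$. Dually, $G(V)$ restricts onto all polynomials of degree at most $t$ on an $e$-dimensional subspace of $\Theta$. Now $G(V)$ is the generic member of the family of spaces of leading forms of elements of $V$ at points $x\in X$. Hence, for general $x$, these leading forms restrict onto all polynomials of degree at most $t$ on a general $e$-dimensional subspace of $T_xX$.

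Let $X'$ be a general $e$-dimensional linear section of $X$. It is irreducible and nondegenerate in $\P^{r-n+e}$. Let $V'$ be the restriction of $V$ to $X'$. For general $x\in X'$, the pair $(x,T_xX')$ is general in the above sense. So $V'$ maps onto $\mathcal O_{X',x}/\mathfrak m_x^{t+1}$. Thus no nonzero operator of order at most $t$ annihilates $V'$, and $\dim S_t(V')=e$. Since $h_{X'}(2)\leq h_X(2)$, Proposition \ref{prop:thick} gives
\[
h_{X'}(i)\geq i^e\Bigl(r+1-n-\frac{nK}{t}(r+1)\Bigr)\geq i^e(1-\eta)(r+1)\qquad\text{for all }i\geq1.
\]

For a general hyperplane $H$ we have $h_X(i)-h_X(i-1)\geq h_{X\cap H}(i)$. Summing over $i$, and repeating this $n-e$ times, we obtain $h_X(m)\geq(1-\eta)\gamma_{n,e}(m)(r+1)$. The example below shows that the constant is best possible.
\end{proof}

\begin{example}\label{ex:sharp}
Let $X\subset\P^r$ be the cone with vertex $\P^{n-e-1}$ over the $d$th Veronese embedding of $\P^e$; the vertex is empty if $n=e$. Then
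\[
\sum_{m\geq0}h_X(m)z^m=\frac{1}{(1-z)^{n-e}}\sum_{i\geq0}\binom{di+e}{e}z^i,
\]
so $h_X(m)/(r+1)$ tends to $\gamma_{n,e}(m)$ as $d\to\infty$. A general fibre of a rational map from $X$ to a variety of dimension less than $e$ has dimension greater than $n-e$. Its projection to the Veronese variety therefore has positive dimension, and spans a linear space of dimension at least $d$. So $X$ is not $(e-1,N)$-fibred when $d\geq N$. This proves that Theorem \ref{thm:higher} is sharp.

For $n=e\geq2$ we have
\[
2<\frac{h_X(2)}{r+1}=\prod_{i=1}^e\frac{2d+i}{d+i}<2^e\qquad\text{for }d\geq2.
\]
Taking $K=2^e$, we see that the bound for the dimension of the base in Theorem \ref{thm:main} cannot be lowered, however large $N$ is. Taking $K=h_X(2)/(r+1)$, we see that $N$ cannot remain bounded as $\varepsilon\to0$, even when $K$ stays bounded.
\end{example}

\end{document}
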